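\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{proposition}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Gal}{Gal}

\title{Dessins d'enfants with few vertices and small Galois orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pakovich and Zapponi used torsion points on elliptic curves to study the fields of definition of certain plane trees and dessins of genus one. This leads to the question of which dessins with a given genus and a given number of vertices can be defined over a number field of small degree.

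We show that, in every genus and for every number of vertices, such dessins satisfy a strong combinatorial constraint. If a dessin has $N$ edges and its field of moduli has degree $d$, then the width of each band of parallel edges is a linear combination of the vertex degrees, with rational coefficients of height at most a power of $d\log N$. Hence at most a power of $d\log N$ dessins in any one passport have a field of moduli of degree at most $d$. The main step is a bound, polynomial in $d\log N$, for the Faltings height of a curve carrying a Belyi function of degree $N$ with few zeros and poles.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the theory of dessins d'enfants is to read off from a dessin the size of its Galois orbit, that is, the degree of its field of moduli. Upper bounds are easy to obtain: conjugate dessins have the same \emph{passport}, the list of degrees of the black vertices, white vertices and faces, so the orbit is no larger than the number of dessins with that passport (see \cite[Section 7]{SV}). Finer Galois invariants give better upper bounds.

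Lower bounds are much harder to come by. One approach is to prove that some prime is highly ramified in the field of moduli. By a theorem of Beckmann \cite{Beckmann} such a prime has to divide the order of the monodromy group, and Wewers \cite{Wewers} described the reduction of a Galois cover at a prime which divides this order exactly once. A second approach is due to Pakovich \cite{Pakovich}, who attached to a plane tree a torsion point on a hyperelliptic Jacobian. When this Jacobian is an elliptic curve, bounds for torsion such as Merel's \cite{Merel} restrict the field of definition of the tree. Zapponi \cite{Zapponi} studied in a similar spirit the dessins of genus one which come from Lam\'e equations, and determined their bad reduction.

The second approach needs a Belyi function with just one zero and one pole, so that its divisor gives a torsion point, and it needs a uniform bound for torsion, which is a conjecture in dimension at least $2$. It is natural to ask what can be said when the genus and the number of zeros and poles are arbitrary but fixed. The corresponding dessins consist of a bounded number of bands of parallel edges. They are encoded by \emph{weighted maps}, the weights being the widths of the bands. The special case of weighted trees is the subject of the book \cite{APZ}.

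In this paper we give a necessary condition for such a dessin to have a small Galois orbit. In a weighted tree every weight is a signed sum of vertex degrees. As soon as the map has a cycle this is no longer so, and the number of dessins with $N$ edges in one passport can grow like a power of $N$. We show that \emph{a weighted map with a small Galois orbit behaves like a tree}: if the orbit has $d$ elements, then every weight is a linear combination of the vertex degrees with rational coefficients whose numerators and denominators are at most $(d\log 3N)^c$ (Theorem \ref{thm:main}). Here $c$ depends only on the genus and the number of vertices. It follows that in \emph{every} passport at most a power of $d\log 3N$ dessins have a field of moduli of degree at most $d$ (Corollary \ref{cor:count}). We also obtain a lower bound for $d$ which can be read off from the weights of an individual dessin (Corollary \ref{cor:lower}). No assumption is made on the monodromy group, the degrees of the faces or the prime factors of $N$.

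The proof has two parts. The first, in Sections \ref{sec:slopes} and \ref{sec:height}, is a height bound. Javanpeykar \cite{Javanpeykar} proved that a curve of genus $g$ with a Belyi function of degree $N$ has Faltings height at most $13\cdot 10^6gN^5$. A bound polynomial in $N$ is of no use for our problem, and we replace it by $C(g,n)(d\log 3N)^{gn+1}$ when the function has $n$ zeros and poles and is defined over a field of degree $d$ (Theorem \ref{thm:height}). Like Javanpeykar, we use a Wronskian and an estimate for wild ramification. The additional point is that a prime contributes only if it divides a current in an electrical network on the reduction graph. Kirchhoff's theorem then shows that such primes are rare, unless the reduction graphs are larger than the height allows.

The second part, in Sections \ref{sec:relations} and \ref{sec:winding}, turns the height bound into a statement about the weights. We control the positions of the vertices and faces by double covers, as in Parshin's construction \cite{Parshin}. We then use Masser's method \cite{Masser} for bounding linear relations in algebraic groups to write a power of the Belyi function as a product of powers of functions of small degree. Passing from heights to Galois orbits in this way is familiar from the work of Masser and Zannier \cite{MZ}.

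Our results do not determine the Galois orbits, and Theorem \ref{thm:main} gives no information about weighted trees. We have not computed the exponent $c$, and we do not know whether the factor $\log 3N$ can be removed from that theorem.

\section{Weighted maps}\label{sec:maps}

All curves are smooth, projective and geometrically connected. A \emph{Belyi function} on a curve $X$ over $\Qbar\subset\C$ is a non-constant map $\beta:X\to\PP^1$ which is unramified outside $\{0,1,\infty\}$. We take its \emph{dessin} to be the graph $\beta^{-1}([-\infty,0])$ on the oriented surface $X(\C)$. Thus the black vertices are the zeros of $\beta$, the white vertices are its poles, and there are $N=\deg\beta$ edges. Each face contains one point of $\beta^{-1}(1)$, and it has $2e$ sides if the ramification index at that point is $e$. Dessins correspond bijectively to isomorphism classes of pairs $(X,\beta)$, on which $\Gal(\Qbar/\Q)$ acts. The fixed field of the stabilizer of a dessin is its \emph{field of moduli}.

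A \emph{weighted map} $(M,w)$ is a bicoloured map $M$, all of whose faces have at least four sides, together with a positive integer $w_E$ for each edge $E$. Replacing each $E$ by $w_E$ parallel edges gives a dessin $M_w$ with $N=\sum w_E$ edges. Conversely, by collapsing the faces with two sides we see that every dessin, other than those of the functions $z^N$, is of the form $M_w$ for a unique weighted map.

We denote by $g$, $n$, $m$ and $f$ the genus and the numbers of vertices, edges and faces of $M$. From $n-m+f=2-2g$ and $4f\leq 2m$ we get
\begin{equation}\label{eq:euler}
2g+n+f=m+2,\qquad m\leq 4g+2n-4.
\end{equation}
So bounding $m$ is the same as bounding $g$ and $n$. If $(X,\beta)$ corresponds to $M_w$, we write
\[
\divi\beta=\sum_{i=1}^n n_iP_i .
\]
The degree of the vertex $P_i$ in $M_w$ is $N_i=|n_i|$, the sum of the weights of the edges at $P_i$. The faces of $M$ correspond to the ramification points $Z_1,\dots,Z_f$ of $\beta$ above $1$. We put $S=\{P_1,\dots,P_n,Z_1,\dots,Z_f\}$.

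The field of moduli need not be a field of definition, but for our dessins the difference is bounded. The argument is that of Birch \cite{Birch}.

\begin{lem}\label{lem:field}
If the field of moduli of $M_w$ has degree $d$, then $X$, $\beta$ and all the points of $S$ can be defined over a number field of degree at most $m\,(m+2)!\,d$.
\end{lem}

\begin{proof}
Choose a point $Z=Z_j$, with ramification index $e$, and a formal parameter $s$ at $Z$ with $\beta=1+s^e$. There are $m$ choices of $(Z,s)$. Expansion in $s$ identifies $\Qbar(X)$ with a subfield $\mathcal F$ of $\Qbar((s))$. Let $\Gal(\Qbar/\Q)$ act on the coefficients of Laurent series. The conjugates of $\mathcal F$ arise in the same way from the conjugates of $(X,\beta)$, so there are at most $md$ of them. The stabilizer of $\mathcal F$ is open, acts continuously and semilinearly on $\mathcal F$, and fixes $\beta$. By Galois descent $(X,\beta)$ has a model over a field of degree at most $md$. The Galois group of this field permutes the set $S$, which has at most $m+2$ elements.
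\end{proof}

\section{Slopes of Belyi functions on skeleta}\label{sec:slopes}

In this section $X$ is a curve of genus $g\geq1$ over a number field $K$ and $\beta\in K(X)$ is a Belyi function of degree $N$, with $P_i$, $n_i$, $Z_j$ and $S$ as above. We assume that the $P_i$ are $K$-rational and that the minimal regular model $\mathcal X$ of $X$ is semistable. The differential $\eta=d\beta/\beta$ has simple poles at the $P_i$, zeros at the $Z_j$, and no other zeros or poles.

Fix a finite place $v$ of $K$ above a prime $p$ and a corresponding embedding $K\subset\C_p$. We normalize $|p|=1/p$ and put $\val=-\log|\cdot|$. Let $\delta_v$ be the number of singular points of the geometric fibre of $\mathcal X$ at $v$. The dual graph $\Gamma_0$ of this fibre has $\delta_v$ edges, all of the same length, and is embedded in the Berkovich curve $X^{\mathrm{an}}$ over $\C_p$.

Let $\Gamma$ be the union of $\Gamma_0$ and the paths joining it to the points of $S$. Its vertices are the vertices of $\Gamma_0$ and the branch points of $\Gamma$. It has finitely many bounded edges, and one infinite edge, or \emph{ray}, for each point of $S$. Each open edge is the skeleton of an open annulus or, for a ray, of a punctured open disc; see \cite{BPR}. For a vertex $x$ of genus $g(x)$ at which $\Gamma$ has $\nu(x)$ tangent directions, put
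\[
\chi(x)=2g(x)-2+\nu(x).
\]
Since $\mathcal X$ is minimal, $\chi(x)\geq0$ for all $x$, and $\chi(x)>0$ if a ray starts at $x$.

We consider the continuous functions
\[
G=-\log|\beta|\qquad\text{and}\qquad F=-\log\|\eta\|
\]
on $\Gamma$. Here $\|\cdot\|$ is the canonical norm on differentials \cite[Section 2]{KRZB}: on an edge, if $t$ is a coordinate on the corresponding annulus or punctured disc, then $\|\varphi\,dt/t\|=|\varphi|$. As $\beta$ and $\eta$ have no zeros or poles outside $S$, both $G$ and $F$ are affine with integer slope on every edge. The function $F$ is constant on the ray to $P_i$, since $\eta$ has a simple pole there. The function $G$ is zero on the ray to $Z_j$, since $\beta(Z_j)=1$.

The slope formula \cite[Section 2.3]{KRZB}, applied to a semistable model whose skeleton is $\Gamma$ with the rays truncated, says that at every vertex $x$
\begin{equation}\label{eq:slope}
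\sum(\text{outgoing slopes of }G)=0,\qquad \sum(\text{outgoing slopes of }F)=\chi(x).
\end{equation}
By the first equation, the absolute values of the slopes of $G$ at the points of a general level set of $G$ add up to $N$. So all slopes of $G$ lie in $[-N,N]$. We define
\[
\rho_v=\max\{\val(a): a\text{ is a non-zero slope of }G\text{ on an edge of }\Gamma\}.
\]
Then $0\leq\rho_v\leq\log N$, and $\rho_v=0$ if $p>N$.

The next lemma expresses the principle that wild ramification stays close to the critical points. For other forms of this principle see \cite{Faber,BIJL,CTT}.

\begin{lem}\label{lem:path}
If $x$ is a vertex of $\Gamma$ with $\chi(x)>0$, then $|G(x)|\leq N\rho_v$.
\end{lem}

\begin{proof}
On an edge where $G$ has slope $\pm a$ we can write $\beta=ct^a(1+\epsilon)$ with $|\epsilon|<1$. Then
\[
\eta=\Big(a+t\frac{d}{dt}\log(1+\epsilon)\Big)\frac{dt}{t}.
\]
The second summand has absolute value less than $1$ on the edge, and its Laurent series has no constant term. Hence $F\geq0$ on $\Gamma$, and $F\leq\val(a)\leq\rho_v$ on the closure of every edge with $a\neq0$.

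By \eqref{eq:slope} there is an edge leaving $x$ along which $F$ has positive slope. If it ends at a vertex $y$, then one of the outgoing slopes of $F$ at $y$ is negative. Since $\chi(y)\geq0$, another one is positive, and we continue in that direction. In this way we obtain a path along which $F$ increases with slope at least $1$. It visits no vertex twice, so it ends with a ray. As $F$ is not constant on this ray, the ray leads to some $Z_j$, and $G$ vanishes on it.

If $G$ is constant along the whole path, then $G(x)=0$. Otherwise let $y$ be the end of the last edge of the path on which $G$ is not constant. Then $G(y)=0$ and $F(y)\leq\rho_v$. The part of the path from $x$ to $y$ has length at most $F(y)-F(x)\leq\rho_v$, and the slopes of $G$ on it are bounded by $N$.
\end{proof}

\begin{lem}\label{lem:kirchhoff}
There is a positive integer $\kappa\leq(\delta_v+1)^g$ such that every slope $a$ of $G$ on $\Gamma$ satisfies $\kappa a=\sum_i r_in_i$ for some integers $r_i\in[-\kappa,\kappa]$.
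\end{lem}

\begin{proof}
Let $\kappa$ be the number of spanning trees of $\Gamma_0$. A spanning tree is obtained by deleting at most $g$ edges, so $\kappa\leq(\delta_v+1)^g$.

An edge of $\Gamma$ outside $\Gamma_0$ cuts off a tree. The slope of $G$ on it is, up to sign, the sum of the $n_i$ over the points $P_i$ at the ends of that tree, so it has the required form.

Since $\mathcal X$ is regular and $P_i$ is $K$-rational, $P_i$ retracts to a vertex $x_i$ of $\Gamma_0$. By \eqref{eq:slope}, $G$ is affine on each edge of $\Gamma_0$, and its slopes form the electrical current in $\Gamma_0$ with equal resistances and with sources of strength $n_i$ at the $x_i$. As $\sum n_i=0$, this current is $\sum n_iI_i$, where $I_i$ is the unit current from $x_i$ to $x_1$. By Kirchhoff's theorem \cite[Chapter II]{Bollobas}, $\kappa I_i$ is the sum, over all spanning trees, of the path from $x_i$ to $x_1$ in the tree. Its value on any edge is therefore an integer in $[-\kappa,\kappa]$.
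\end{proof}

\section{Bounding the Faltings height}\label{sec:height}

We keep the assumptions of Section \ref{sec:slopes}, and put $d=[K:\Q]$ and $\mu_v=[K_v:\Q_v]/d$. The stable Faltings height of $X$ is
\[
h_F(X)=-\sum_v\mu_v\log\|\alpha_1\wedge\dots\wedge\alpha_g\|_v,
\]
where $\alpha_1,\dots,\alpha_g$ is any basis of $H^0(X,\Omega^1)$. The norms come from the lattice $H^0(\mathcal X,\omega)$ at the finite places, and from the inner product $\frac i2\int\alpha\wedge\overline{\alpha'}$ at the infinite places.

We will use the following known inequality. It follows from the arithmetic Noether formula \cite{Faltings84,MoretBailly}, the inequality $\omega^2\geq0$ of Faltings \cite{Faltings84}, and Wilms's lower bound $-2g\log(2\pi^4)$ for Faltings' delta invariant \cite{Wilms}.

\begin{thm}\label{thm:noether}
There is a constant $C_0=C_0(g)$ such that $H=h_F(X)+C_0$ is positive and
\[
\sum_{v\nmid\infty}\delta_v\log\mathrm{N}(v)\leq12\,dH,
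\]
where $\mathrm N(v)$ is the size of the residue field.
\end{thm}

\begin{proposition}\label{prop:wronskian}
Put $\rho=\sum_{v\nmid\infty}\mu_v\rho_v$. Then $h_F(X)\leq2g^2n\rho+C_1$ with $C_1=C_1(g)$.
\end{proposition}

\begin{proof}
Choose a zero $P$ of $\beta$ of order $e\geq N/n$ and a local parameter $z\in K(X)$ at $P$. Write $\beta=bz^e+\cdots$ with $b\in K^*$. Choose a basis
\[
\alpha_i=(z^{k_i}+\cdots)\,dz,\qquad 0\leq k_1<\dots<k_g\leq2g-2,
\]
of $H^0(X,\Omega^1)$. Put $\alpha=\alpha_1\wedge\dots\wedge\alpha_g$ and $W=\sum(k_i+1)\leq2g^2$.

For each place $v$ we choose an open disc $U$ around $P$ with a coordinate $t$, vanishing at $P$, which identifies $U$ with $\{|t|<1\}$. We write $z=\lambda t+\cdots$, so that $\beta=b\lambda^et^e+\cdots$.

If $v$ is infinite, let $U$ be the component of $\{|\beta|<1\}$ containing $P$. Since $\beta$ is unramified above the punctured unit disc, $U$ is a disc and we can choose $t$ with $\beta=t^e$. Thus $-\log|b\lambda^e|_v=0$.

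If $v$ is finite, let $U$ be the disc corresponding to the ray of $\Gamma$ which leads to $P$, and let $x$ be the vertex at which this ray starts. On $U$ we have $|\beta|=|b\lambda^e||t|^e$. By Lemma \ref{lem:path}, $-\log|b\lambda^e|_v=G(x)\leq N\rho_v$.

Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of the regular differentials if $v$ is infinite, and a basis of the lattice if $v$ is finite. Write $\omega_j=\sum_kc_{j,k}t^k\,dt$ on $U$. In the infinite case, integration over $U$ gives $\pi\sum_k|c_{j,k}|^2/(k+1)\leq1$. In the finite case $U$ lies in the residue disc of a smooth point of $\mathcal X$, on which $\omega_j$ has an integral expansion. The inclusion of $U$ in this residue disc is given by a power series with integral coefficients, so $|c_{j,k}|\leq1$. Hence $|\det(c_{j,k_i})|_v\leq C_v$, where $C_v=1$ for finite $v$ and $C_v$ depends only on $g$ for infinite $v$.

The corresponding matrix for the basis $\alpha_i$ is triangular with determinant $\lambda^W$. Therefore $|\lambda|_v^W\leq C_v\|\alpha\|_v$, that is,
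\[
-\log\|\alpha\|_v\leq\frac We\big(\log|b|_v-\log|b\lambda^e|_v\big)+\log C_v .
\]
Multiply by $\mu_v$ and sum over $v$. By the product formula for $b$ we get $h_F(X)\leq WN\rho/e+C_1$.
\end{proof}

\begin{thm}\label{thm:height}
Let $X$ be a curve of genus $g\geq1$ over a number field $K$ of degree $d$, and let $\beta\in K(X)$ be a Belyi function of degree $N$ with $n$ distinct zeros and poles. Then
\[
h_F(X)\leq C\,(d\log3N)^{gn+1},
\]
where $C$ depends only on $g$ and $n$.
\end{thm}

\begin{proof}
We adjoin to $K$ the coordinates of the $P_i$ and of the $15$-torsion points of the Jacobian. This multiplies $d$ by a factor bounded in terms of $g$ and $n$, and afterwards the assumptions of Section \ref{sec:slopes} hold. Let $L$ be a positive integer. We split the finite places into two sets.

Suppose first that $\delta_v<L$. Let $\Pi$ be the product of all the non-zero integers of the form $\sum r_in_i$ with $r_i\in\Z\cap[-L^g,L^g]$. By Lemma \ref{lem:kirchhoff}, every non-zero slope of $G$ at $v$ divides $\Pi$, so $\rho_v\leq-\log|\Pi|_v$. By the product formula, these places contribute to $\rho$ at most
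\[
\log|\Pi|\leq(2L^g+1)^n\log(2L^gN).
\]

By Theorem \ref{thm:noether} there are at most $12dH/(L\log2)\leq18dH/L$ places with $\delta_v\geq L$. Each of them contributes at most $\log N$ to $\rho$. Proposition \ref{prop:wronskian} now gives
\[
H\leq C_0+C_1+2g^2n(2L^g+1)^n\log(2L^gN)+\frac{36g^2nd\log N}{L}\,H .
\]
Take $L=\lceil72g^2nd\log3N\rceil$. The last term is then at most $H/2$, and the theorem follows.
\end{proof}

\section{Determining the relations among the vertices}\label{sec:relations}

In this section $(X,\beta)$ corresponds to a weighted map of genus $g\geq2$ with $m$ edges, $d$ is the degree of its field of moduli, and $K$ is a field as in Lemma \ref{lem:field}. We call a quantity \emph{small} if it is at most $(d\log3N)^c$ for some $c$ depending only on $m$. Since $d\log3N\geq\log6>1$, constants depending only on $m$ are small, and so is $[K:\Q]$.

\subsection{Heights of the marked points}

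We give each quasi-projective variety over $\Qbar$ the logarithmic Weil height $h$ coming from some fixed locally closed embedding in projective space. We will use the following standard facts, which are proved by Noetherian induction. For a morphism $\phi$ of such varieties we have $h(\phi(x))\ll h(x)+1$. If $\phi$ has finite fibres, then also $h(x)\ll h(\phi(x))+1$.

Write $S=\{Q_1,\dots,Q_k\}$, with $k=n+f$. Let $T$ be the fine moduli space of curves of genus $g$ with $k$ distinct marked points and a level $3$ structure. Let $x\in T(\Qbar)$ be a point given by $(X,Q_1,\dots,Q_k)$.

\begin{proposition}\label{prop:moduli}
The heights $h_F(X)$ and $h(x)$ are small.
\end{proposition}

\begin{proof}
For $h_F(X)$ this is Theorem \ref{thm:height}. For $2\leq j\leq k$, a square root of $\mathcal O(Q_1+Q_j)$ defines a double cover $\pi_j:Y_j\to X$ of genus $2g$, branched exactly at $Q_1$ and $Q_j$. It can be defined over an extension of $K$ of degree at most $2^{2g}$. The function $\beta\circ\pi_j$ is again a Belyi function. It has degree $2N$ and at most $2n$ zeros and poles. So $h_F(Y_j)$ is small by Theorem \ref{thm:height}. The Weil height on the coarse moduli space $A_{2g}$ of principally polarized abelian varieties is $\ll\max(1,h_F)$ \cite{Faltings83,Pazuki}. Hence the Jacobian of $Y_j$ gives a point of $A_{2g}$ of small height.

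Let $T'\to T$ be the finite cover which parametrizes the choices of these $k-1$ square roots. The Jacobians of the $Y_j$ define a morphism $T'\to A_{2g}^{k-1}$, and it is enough to show that its fibres are finite. By Torelli's theorem the image of a point determines the curves $Y_j$. There are finitely many possibilities for $X$, as it is the quotient of $Y_2$ by an involution. For each of them there are finitely many maps $Y_j\to X$ of degree $2$, since $g\geq2$, and so finitely many possibilities for the branch points $Q_1,Q_j$.
\end{proof}

\subsection{Small relations}

The following is a weak form of Masser's lemma on linear relations \cite{Masser}. A \emph{seminorm} on an abelian group is a non-negative function with $|a+b|\leq|a|+|b|$ and $|la|=|l||a|$ for $l\in\Z$. A \emph{relation} among $a_1,\dots,a_r$ is a vector $(l_i)\in\Z^r$ with $\sum l_ia_i=0$.

\begin{lem}\label{lem:box}
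Let $A$ be an abelian group with a seminorm, in which at most $\tau$ elements satisfy $|a|<\varepsilon$. Let $a_1,\dots,a_r\in A$ satisfy $|a_i|\leq R$, where $R\geq\varepsilon$. Then every relation among the $a_i$ is a $\Q$-linear combination of relations whose entries are at most $L=\lceil\tau(7rR/\varepsilon)^{r-1}\rceil$ in absolute value.
\end{lem}

\begin{proof}
The space of linear dependences in $A\otimes\Q$ is spanned by those of minimal support, and each of these is determined up to a scalar by its support. So it is enough to find one non-zero relation with entries at most $L$ among $s\leq r$ of the $a_i$ which generate a group of rank $s-1$.

The $(L+1)^s$ combinations of these elements with coefficients in $\{0,\dots,L\}$ lie in a ball of radius $sLR$ in a seminormed real space of dimension $s-1$. This ball is covered by at most $(7sLR/\varepsilon)^{s-1}$ balls of radius $\varepsilon/3$. One of them contains more than $\tau$ of the combinations. Subtracting one such combination from each of them gives elements of seminorm less than $\varepsilon$, so two of the combinations are equal in $A$.
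\end{proof}

To apply this to the Jacobian we need the following results of Bosser and Gaudron and of Gaudron and R\'emond. They are proved with explicit constants, which we will not need.

\begin{thm}[\cite{BG,GR}]\label{thm:small}
For each $g$ there is a constant $c$ with the following property. Let $J$ be a principally polarized abelian variety of dimension $g$ over a number field $K$, let $\hat h$ be the N\'eron--Tate height of the polarization, and put $B=2[K:\Q]\max(1,h_F(J))$. Then $\#J(K)_{\mathrm{tors}}\leq B^c$, and $\hat h(y)\geq B^{-c}$ for every non-torsion point $y\in J(K)$.
\end{thm}

The analogous statements for $\Gm$ are classical. The field $K$ contains at most $2[K:\Q]^2$ roots of unity, and every other element of $K^*$ has height $\gg[K:\Q]^{-2}$ by Dobrowolski's theorem \cite{Dobrowolski}.

\begin{proposition}\label{prop:monomial}
There are functions $u_1,\dots,u_s$ on $X$ of small degree such that
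\begin{itemize}
\item[a)] their divisors are linearly independent and supported on $\{P_1,\dots,P_n\}$,
\item[b)] $u_j(Z_i)=1$ for all $i$ and $j$,
\item[c)] $\beta^{l_0}=u_1^{l_1}\cdots u_s^{l_s}$ for some integers $l_0\geq1$ and $l_1,\dots,l_s$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal J\to T$ be the Jacobian of the universal curve, and let $\mathcal G\to T$ be its generalized Jacobian with modulus $Z_1+\dots+Z_f$. This is an extension of $\mathcal J$ by $\Gm^{f-1}$, and it is a quasi-projective variety. The divisors $P_i-P_1$, for $2\leq i\leq n$, define sections of $\mathcal G$. Let $y_i\in\mathcal G_x$ be their values at $x$, and let $\bar y_i$ be the images of the $y_i$ in the Jacobian $J=\mathcal J_x$ of $X$. A vector $(b_i)$ is a relation among the $y_i$ if and only if $\sum b_i(P_i-P_1)$ is the divisor of a function which takes the value $1$ at all of $Z_1,\dots,Z_f$. In particular $\mathbf n=(n_2,\dots,n_n)$ is a relation.

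By Proposition \ref{prop:moduli} the Weil heights of the $y_i$ and the $\bar y_i$ are small. By the theorem of Silverman and Tate \cite[Theorem A]{Silverman} we have $\hat h(\bar y_i)\ll h(\bar y_i)+h(x)+1$, so $\hat h(\bar y_i)$ is small as well. We apply Lemma \ref{lem:box} to $J(K)$ with the seminorm $\hat h^{1/2}$, using Theorem \ref{thm:small}. We find relations $\mathbf b_1,\dots,\mathbf b_r$ among the $\bar y_i$, with $r<n$ and with small entries, whose $\Q$-span contains $\mathbf n$.

Let $t_j=\sum_ib_{j,i}y_i$. This point lies in the torus $\Gm^{f-1}(K)$: its coordinates are the ratios of the values at the $Z_i$ of a function over $K$ with divisor $\sum_ib_{j,i}(P_i-P_1)$. We claim that $t_j$ has small height. Addition and subtraction are morphisms $\mathcal G\times_T\mathcal G\to\mathcal G$, so there is a constant $C=C(m)$ with
\[
h(y\pm y')+1\leq C\max\big(h(y)+1,h(y')+1\big)
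\]
for $y,y'$ in the same fibre. By repeated doubling, $t_j$ is obtained from the $y_i$ in $O(n\log(2\max_i|b_{j,i}|))$ such steps. So its height as a point of $\mathcal G$ is small. Since $\Gm^{f-1}\times T\to\mathcal G$ is injective, its coordinates in the torus have small height too.

We now apply Lemma \ref{lem:box} to $t_1,\dots,t_r\in\Gm^{f-1}(K)$, taking as seminorm the sum of the heights of the coordinates. A non-zero multiple of $\mathbf n$ is of the form $\sum e_j\mathbf b_j$ with $e_j\in\Z$, and then $(e_j)$ is a relation among the $t_j$. Hence it is a $\Q$-linear combination of relations $(e'_j)$ with small entries. The corresponding vectors $\sum e'_j\mathbf b_j$ are relations among the $y_i$ with small entries, and $\mathbf n$ lies in their $\Q$-span. Choose a basis of this span from among them, and let $u_1,\dots,u_s$ be the corresponding functions. They satisfy a) and b). For suitable $l_0,\dots,l_s$ the two sides of c) have the same divisor, and they agree at $Z_1$, so they are equal.
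\end{proof}

\section{Bounding winding numbers}\label{sec:winding}

The set $\{|\beta|=1\}\subset X(\C)$ is the dual graph of the dessin $M_w$. Its vertices are the points of $\beta^{-1}(1)$, and $\beta$ winds once around the unit circle along each of its edges. For an edge $E$ of $M$, the $w_E$ dual edges which cross the corresponding band of $M_w$ are joined at points where $\beta$ is unramified. They form a path $\gamma_E$ whose end points lie in $\{Z_1,\dots,Z_f\}$, and which is injective except that its end points may coincide. With a suitable orientation,
\begin{equation}\label{eq:period}
w_E=\frac1{2\pi i}\int_{\gamma_E}\frac{d\beta}{\beta}.
\end{equation}
We need to know that a function of small degree winds only a few times along $\gamma_E$, however large $N$ is. B\'ezout's theorem alone would give a bound involving $N$, so we first apply Rolle's theorem, in the manner of Khovanskii \cite{Khovanskii}.

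\begin{lem}\label{lem:winding}
Let $u$ be a non-constant function on $X$ whose zeros and poles lie in $\{P_1,\dots,P_n\}$. The total variation of $\arg u$ along $\gamma_E$ is at most $2\pi(4g+2n)\deg u$.
\end{lem}

\begin{proof}
Let $A(\theta)$ be the number of points of $X(\C)$ with $|\beta|=1$ and $\arg u=\theta$. The total variation is at most $\int_0^{2\pi}A(\theta)\,d\theta$, so it is enough to show that $A(\theta)\leq(4g+2n)\deg u$ for all but finitely many $\theta$. Put
\[
\varphi=\frac{d\beta/\beta}{du/u}.
\]
This is a ratio of two sections of $\Omega^1(P_1+\dots+P_n)$, so it has degree at most $2g-2+n$. If $\varphi$ is constant, then it is a non-zero rational number, as one sees from the residues. In that case $|u|$ is constant on $\{|\beta|=1\}$, and $A(\theta)\leq\deg u$.

Suppose that $\varphi$ is not constant, and that the half-line $\{\arg=\theta\}$ in $\C^*$ contains no critical value of $u$. Its preimage under $u$ consists of $\deg u$ arcs, each parametrized by $\log|u|$. With respect to this parameter the derivative of $\log|\beta|$ is $\operatorname{Re}\varphi$. By Rolle's theorem $A(\theta)\leq\deg u+A'(\theta)$, where $A'(\theta)$ is the number of points with $\arg u=\theta$ and $\operatorname{Re}\varphi=0$.

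Let $\bar X$ be the complex conjugate curve, with the conjugate functions $\bar u$ and $\bar\varphi$. Each point $z$ counted by $A'(\theta)$ gives a point $(z,\bar z)$ on both of the curves
\[
u(z)=e^{2i\theta}\,\bar u(z')\qquad\text{and}\qquad\varphi(z)=-\bar\varphi(z')
\]
in $X\times\bar X$. The curves of the first kind for different values of $e^{2i\theta}$ have no common component. So for all but finitely many $\theta$ the two curves meet in a finite set. They are numerically equivalent to $\deg u$ and $\deg\varphi$ times the sum of a horizontal and a vertical fibre, respectively. Hence $A'(\theta)\leq2\deg u\deg\varphi$, and the lemma follows.
\end{proof}

\section{Two examples}\label{sec:examples}

We first look at a family in which the fields of moduli can be written down. Let $0<a<k$ and $\zeta=e^{2\pi ia/k}$. Define a function $u$ of degree $2$ on $\PP^1$ by $(u-1)/(u-\zeta)=z^2$, and put $\beta=u^k$. This is a Belyi function. Its weighted map is a cycle of length $4$ on the sphere with weights $a,k-a,a,k-a$. All vertices have degree $k$, so the passport does not depend on $a$.

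The function $\beta$ determines the ratio $\zeta^{\pm1}$ of the two critical values of $u$, and conversely. Hence the field of moduli is $\Q(\zeta+\zeta^{-1})$. It has small degree exactly when $a/k$ has small denominator, which is the behaviour described by Theorem \ref{thm:main} below. The integer $q$ in that theorem has to be divisible by the order of $\zeta$. So the bound there must grow at least linearly with $d$.

The second example concerns Theorem \ref{thm:height}. For $k\geq2$ the function $k^k(k-1)^{1-k}x(1-x)^{k-1}$ is a Belyi function of degree $2k$ on the elliptic curve $y^2=x(x-1)(kx-1)$ over $\Q$. It has three zeros and poles, and the Faltings height of the curve is $\gg\log k$ for large $k$. So the bound in that theorem must grow at least linearly with $\log N$.

\section{Final results}\label{sec:final}

\begin{thm}\label{thm:main}
For every $m$ there is a constant $c$ with the following property. Let $(M,w)$ be a weighted map with $m$ edges, total weight $N$ and vertex degrees $N_1,\dots,N_n$, and let $d$ be the degree of the field of moduli of $M_w$. Then there are integers $q\geq1$ and $a_{E,i}$, all of absolute value at most $(d\log3N)^c$, such that
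\[
q\,w_E=\sum_{i=1}^na_{E,i}N_i\qquad\text{for every edge $E$ of $M$.}
\]
\end{thm}

\begin{proof}
Suppose first that $g\geq2$, and take $u_1,\dots,u_s$ and $l_0,\dots,l_s$ as in Proposition \ref{prop:monomial}. Since $u_j=1$ at both ends of $\gamma_E$, the number
\[
w_{E,j}=\frac1{2\pi i}\int_{\gamma_E}\frac{du_j}{u_j}
\]
is an integer. By Lemma \ref{lem:winding} its absolute value is small. Put $\xi_j=l_j/l_0$. From $\beta^{l_0}=\prod u_j^{l_j}$ and \eqref{eq:period} we get
\[
n_i=\sum_j\xi_j\ord_{P_i}(u_j),\qquad w_E=\sum_j\xi_jw_{E,j}.
\]
The matrix $(\ord_{P_i}(u_j))$ has rank $s$ and small entries. Let $q$ be the absolute value of one of its non-zero $s\times s$ minors. By Cramer's rule each $q\xi_j$ is a linear combination of the $n_i=\pm N_i$ with small integer coefficients. Hence so is each $qw_E$.

If $g\leq1$, choose a cover $\pi:X'\to X$ of genus $2$ and degree at most $5$ which is unramified outside $S$. For $g=1$ we take a double cover branched at two points of $S$, and for $g=0$ a cyclic cover of degree $5$ branched at three points of $S$. Then $\beta\circ\pi$ is a Belyi function, and its weighted map is $\pi^{-1}(M)$. This map has at most $5m$ edges, each with the weight of its image in $M$. Each of its vertex degrees is some $N_i$ multiplied by an integer between $1$ and $5$. Every conjugate of $(X',\beta\circ\pi)$ is a cover of degree at most $5$ of a conjugate of $(X,\beta)$, unramified outside the corresponding set $S$. The number of such covers is at most $d$ times a constant depending on $m$. So the theorem for $\pi^{-1}(M)$ implies the theorem for $M$.
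\end{proof}

\begin{cor}\label{cor:count}
For all $g$ and $n$ there is a constant $c$ with the following property. Let $N_1,\dots,N_n$ be positive integers with sum $2N$, and let $d\geq1$. Among the dessins of genus $g$ with $n$ vertices of degrees $N_1,\dots,N_n$, at most $(d\log3N)^c$ have a field of moduli of degree at most $d$.
\end{cor}

\begin{proof}
Apart from that of $z^N$, each of these dessins is of the form $M_w$. By \eqref{eq:euler} the number of possible maps $M$, with their vertices labelled, is bounded in terms of $g$ and $n$. Given $M$, the weights are determined by the $mn+1$ integers $q$ and $a_{E,i}$ of Theorem \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:lower}
For every $m$ there is a constant $\delta>0$ with the following property. Let $(M,w)$ be a weighted map with $m$ edges and total weight $N$ which is not a tree. Suppose that every non-zero integer relation $\sum r_Ew_E=0$ has $\max|r_E|\geq R$. Then the field of moduli of $M_w$ has degree at least $R^\delta/\log3N$.
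\end{cor}

\begin{proof}
Let $E$ be an edge on a cycle of $M$. Regard the $N_i$ as linear forms in the weights, and consider the linear form $qw_E-\sum_ia_{E,i}N_i$ of Theorem \ref{thm:main}. It vanishes at $w$, and its coefficients are at most $3(d\log3N)^c$ in absolute value. Since $M$ is bicoloured, the cycle has even length. Giving its edges the values $1$ and $-1$ alternately, and all other edges the value $0$, makes every $N_i$ vanish but not $w_E$. So the form is non-zero, and $R\leq3(d\log3N)^c\leq(d\log3N)^{c+2}$.
\end{proof}

For example, if $M$ is not a tree and its edges have the weights $1,k,k^2,\dots,k^{m-1}$, in any order, then we can take $R=k$. The Galois orbit of this dessin has at least $k^{\delta/2}$ elements for all $k$ which are large enough in terms of $m$.

\begin{thebibliography}{99}

\bibitem{APZ} N. M. Adrianov, F. Pakovich and A. K. Zvonkin, \emph{Davenport--Zannier polynomials and dessins d'enfants}, Math. Surveys Monogr. 249, Amer. Math. Soc., 2020.

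\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, in Tropical and non-Archimedean geometry, Contemp. Math. 605, Amer. Math. Soc., 2013.

\bibitem{Beckmann} S. Beckmann, \emph{Ramified primes in the field of moduli of branched coverings of curves}, J. Algebra 125 (1989).

\bibitem{BIJL} R. Benedetto, P. Ingram, R. Jones and A. Levy, \emph{Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps}, Duke Math. J. 163 (2014).

\bibitem{Birch} B. Birch, \emph{Noncongruence subgroups, covers and drawings}, in The Grothendieck theory of dessins d'enfants, London Math. Soc. Lecture Note Ser. 200, 1994.

\bibitem{Bollobas} B. Bollob\'as, \emph{Modern graph theory}, Grad. Texts in Math. 184, Springer, 1998.

\bibitem{BG} V. Bosser and \'E. Gaudron, \emph{Logarithmes des points rationnels des vari\'et\'es ab\'eliennes}, Canad. J. Math. 71 (2019).

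\bibitem{CTT} A. Cohen, M. Temkin and D. Trushin, \emph{Morphisms of Berkovich curves and the different function}, Adv. Math. 303 (2016).

\bibitem{Dobrowolski} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem{Faber} X. Faber, \emph{Topology and geometry of the Berkovich ramification locus for rational functions, II}, Math. Ann. 356 (2013).

\bibitem{Faltings83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{Faltings84} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu 24 (2025).

\bibitem{Javanpeykar} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, with an appendix by P. Bruin, Algebra Number Theory 8 (2014).

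\bibitem{KRZB} E. Katz, J. Rabinoff and D. Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. 165 (2016).

\bibitem{Khovanskii} A. G. Khovanskii, \emph{Fewnomials}, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.

\bibitem{Masser} D. Masser, \emph{Linear relations on algebraic groups}, in New advances in transcendence theory, Cambridge Univ. Press, 1988.

\bibitem{MZ} D. Masser and U. Zannier, \emph{Torsion anomalous points and families of elliptic curves}, Amer. J. Math. 132 (2010).

\bibitem{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).

\bibitem{MoretBailly} L. Moret-Bailly, \emph{La formule de Noether pour les surfaces arithm\'etiques}, Invent. Math. 98 (1989).

\bibitem{Pakovich} F. Pakovich, \emph{Combinatoire des arbres planaires et arithm\'etique des courbes hyperelliptiques}, Ann. Inst. Fourier 48 (1998).

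\bibitem{Parshin} A. N. Parshin, \emph{Algebraic curves over function fields I}, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968).

\bibitem{Pazuki} F. Pazuki, \emph{Theta height and Faltings height}, Bull. Soc. Math. France 140 (2012).

\bibitem{SV} J. Sijsling and J. Voight, \emph{On computing Belyi maps}, arXiv:1311.2529.

\bibitem{Silverman} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem{Wewers} S. Wewers, \emph{Three point covers with bad reduction}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Wilms} R. Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. 209 (2017).

\bibitem{Zapponi} L. Zapponi, \emph{Lam\'e curves with bad reduction}, arXiv:math/0611429.

\end{thebibliography}

\end{document}
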